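\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts,enumerate,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ass}{Ass}

\begin{document}
\title{On algebraic actions of zero entropy and their measurable morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ and $Y$ be compact metrizable abelian groups on which $\Z^d$ acts by automorphisms.
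Suppose that the action on $X$ is mixing, that the action on $Y$ has zero entropy, and that $Y$ is totally disconnected.
We show that every measurable equivariant map $X \to Y$ coincides almost everywhere with a continuous polynomial map of degree at most $d-1$, and that this bound is optimal.
This solves the polynomial rigidity problem for totally disconnected groups.
In particular, two mixing linear subshifts of zero entropy over a finite field are measurably conjugate if and only if they are topologically conjugate.
We also prove that every measurable factor of such a subshift is a topological factor.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $d \geq 1$ be an integer and let $X$ be a compact metrizable abelian group, with Haar probability measure $\lambda_X$.
An \emph{algebraic $\Z^d$-action} on $X$ is a homomorphism $\alpha \colon n \mapsto \alpha^n$ from $\Z^d$ to the group of continuous automorphisms of $X$.
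It preserves $\lambda_X$.
It is \emph{mixing} if $\lambda_X(U \cap \alpha^{-n}V) \to \lambda_X(U)\lambda_X(V)$ as $n \to \infty$, for all Borel sets $U,V \subset X$.
Its \emph{entropy} is its topological entropy, which is also its entropy with respect to $\lambda_X$ (see \cite{lsw,schmidt-book}).
\par
The basic examples on totally disconnected groups are the \emph{linear subshifts}.
These are the closed shift-invariant vector subspaces of $A^{\Z^d}$, where $A$ is a finite-dimensional vector space over a finite field.
For $d \geq 2$, many of them are mixing and have zero entropy.
The first to be noticed was Ledrappier's subshift \cite{ledrappier}, which consists of the $x \in \F_2^{\Z^2}$ such that $x(n) + x(n+e_1) + x(n+e_2) = 0$ for all $n \in \Z^2$.
\par
Let $\alpha$ and $\beta$ be algebraic $\Z^d$-actions on $X$ and $Y$.
A \emph{measurable equivariant map} is a Borel map $\varphi \colon X \to Y$ such that $\varphi \circ \alpha^n = \beta^n \circ \varphi$ almost everywhere, for each $n \in \Z^d$.
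It is a \emph{factor map} if moreover $\varphi_*\lambda_X = \lambda_Y$.
A factor map which is invertible modulo null sets is a \emph{measurable conjugacy}.
\par
For $h \in X$ and a map $f$ from $X$ to an abelian group, we set
\[
(\Delta_h f)(x) \coloneqq f(x+h) - f(x).
\]
A map $\varphi \colon X \to Y$ is \emph{polynomial of degree at most $k$} if it is continuous and $\Delta_{h_0} \cdots \Delta_{h_k}\varphi = 0$ for all $h_0,\dots,h_k \in X$.
The polynomial maps of degree at most $1$ are the \emph{affine} maps, that is, the sums of a constant and a continuous homomorphism.
\par
Algebraic $\Z^d$-actions with completely positive entropy are Bernoulli \cite{rudolph-schmidt}, so that their measurable structure retains nothing but their entropy.
Mixing actions of zero entropy behave in the opposite way (see \cite{schmidt-ecm} for a survey).
Kitchens and Schmidt \cite{ks-rigidity} proved that measurable conjugacies between irreducible, mixing, and expansive actions are affine when $d \geq 2$.
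Results of the same kind for tori and solenoids are in \cite{kks,el}.
Bhattacharya \cite{bh-duke} then found two mixing actions of zero entropy, on totally disconnected groups, which are measurably conjugate but not algebraically conjugate.
Further non-affine maps were given by Bhattacharya and Schmidt \cite{bs}.
The maps in these examples are polynomial.
This led to the following problem, which goes back to Bhattacharya and Schmidt (see \cite{bh-duke,bs} and the lecture notes \cite{schmidt-pims}).

\medskip
\noindent
{\bf Polynomial rigidity problem.}
{\it Is every measurable conjugacy, and more generally every factor map, between mixing algebraic $\Z^d$-actions of zero entropy almost everywhere equal to a polynomial map? In particular, is it continuous?}
\medskip

The positive results known to us require an additional hypothesis, under which the map turns out to be affine.
Bhattacharya and Schmidt \cite{bs} treat totally disconnected groups when the restriction of $\alpha$ to some subgroup of infinite index is expansive and has completely positive entropy.
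Bhattacharya treats the case where all subactions of lower rank have completely positive entropy in \cite{bh-tams}, and he uses an assumption on the orders of mixing in \cite{bh-mixing}.
See also \cite{einsiedler,ew}.
As far as we know, even continuity was open for general mixing linear subshifts of zero entropy.
\par
Our first result solves the problem whenever the target group is totally disconnected.
Neither action is assumed to be expansive, and the map need not be a factor map.

\begin{theorem}
\label{t:main}
Let $\alpha$ be a mixing algebraic $\Z^d$-action on $X$.
Let $\beta$ be an algebraic $\Z^d$-action of zero entropy on a totally disconnected group $Y$.
Then every measurable equivariant map $\varphi \colon X \to Y$ coincides almost everywhere with a polynomial map of degree at most $d-1$.
\end{theorem}

For every $d \geq 2$, the degree $d-1$ is attained by an automorphism of a mixing linear subshift of zero entropy (see Section~\ref{s:sharp}).
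In symbolic terms, Theorem~\ref{t:main} gives the following.

\begin{corollary}
\label{c:ca}
Let $A$ and $B$ be finite-dimensional vector spaces over a finite field of characteristic $p$.
Let $\Sigma_1 \subset B^{\Z^d}$ be a mixing linear subshift and let $\Sigma_2 \subset A^{\Z^d}$ be a linear subshift of zero entropy.
Then every measurable equivariant map $\Sigma_1 \to \Sigma_2$ coincides almost everywhere with a cellular automaton whose local rule is given, in coordinates over $\F_p$, by polynomials of degree at most $d-1$.
\end{corollary}

We can also say where the non-linear terms occur.
Let $R \coloneqq \Z[\Z^d]$ and let $E$ be an $R$-module.
If $e \in E$ has finite additive order, we denote by $\dim(e)$ the Krull dimension of $R/\Ann(e)$, with $\dim(0) = -1$.
We set
\[
E_j \coloneqq \{e \in E : e \text{ has finite order and } \dim(e) \leq j\}.
\]
The Pontryagin duals $M$ of $X$ and $N$ of $Y$ are $R$-modules.
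We write $M_j^\perp \subset X$ for the annihilator of $M_j$, whose dual is $M/M_j$.

\begin{theorem}
\label{t:triangular}
Keep the hypotheses of Theorem~\ref{t:main} and replace $\varphi$ by its continuous version.
Then, for each $1 \leq j \leq d-1$, there is a unique $R$-linear map $L_j \colon N_j/N_{j-1} \to M_j/M_{j-1}$ such that
\begin{equation}
\label{e:triangular}
\psi\big(\varphi(x+h) - \varphi(x)\big) = (L_j\psi)(h) \quad \text{for all } \psi \in N_j, \ x \in X, \ h \in M_{j-1}^\perp.
\end{equation}
In particular, $\varphi$ is affine if $M_{j-1} = 0$ and $N = N_j$ for some $j$.
\end{theorem}

\begin{corollary}
\label{c:conjugacy}
Let $\alpha$ and $\beta$ be mixing algebraic $\Z^d$-actions of zero entropy on totally disconnected groups $X$ and $Y$.
Then the following conditions are equivalent:
\begin{enumerate}[\rm (a)]
\item $\alpha$ and $\beta$ are measurably conjugate;
\item $\alpha$ and $\beta$ are topologically conjugate;
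\item there is an equivariant bijection $\varphi \colon X \to Y$ such that $\varphi$ and $\varphi^{-1}$ are polynomial of degree at most $d-1$.
\end{enumerate}
If they hold, then the $R$-modules $M_j/M_{j-1}$ and $N_j/N_{j-1}$ are isomorphic for all $1 \leq j \leq d-1$.
\end{corollary}

By the example in \cite{bh-duke}, the modules $M$ and $N$ themselves need not be isomorphic.
\par
Our last theorem concerns arbitrary measurable factors, which carry no algebraic structure a priori.
It is in the spirit of Ratner's theorem on factors of horocycle flows \cite{ratner}.

\begin{theorem}
\label{t:factors}
Let $\alpha$ be a mixing algebraic $\Z^d$-action of zero entropy on a totally disconnected group $X$.
Let $\AAA$ be an $\alpha$-invariant $\sigma$-algebra of Borel subsets of $X$.
Then there exist a compact metrizable space $Z$ with a continuous $\Z^d$-action and a continuous equivariant surjection $\pi \colon X \to Z$ such that $\AAA$ is, modulo null sets, the inverse image under $\pi$ of the Borel $\sigma$-algebra of $Z$.
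\end{theorem}

\begin{corollary}
\label{c:factors}
Let $\alpha$ and $X$ be as in Theorem~\ref{t:factors}.
Then the following hold:
\begin{enumerate}[\rm (i)]
\item no nontrivial measurable factor of $\alpha$ is mixing of all orders;
\item if $\varphi \colon X \to Y$ is a factor map onto an algebraic $\Z^d$-action, then $Y$ is totally disconnected and $\varphi$ coincides almost everywhere with a polynomial map of degree at most $d-1$.
\end{enumerate}
\end{corollary}

Thus the problem has a positive answer as soon as one of the two groups is totally disconnected.
We do not settle the case where neither is (see Section~\ref{s:connected}).
\par
Our use of annihilators resembles the method of Ceccherini-Silberstein, Coornaert, and Phung \cite{ccp}.
They encode a linear subshift by the ideal of linear cellular automata that vanish on it, and they derive dynamical statements from the Noetherian property of the group algebra (for $\Z^d$, this dictionary goes back to \cite{ks-aut}).
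We work with the annihilator of a \emph{measurable function} on $X$.
In characteristic $p$, a relation in this ideal remains valid after dilation by $p^k$.
Letting $k \to \infty$, we obtain a functional equation on a compact group whose coordinates are pairwise independent.
This equation forces the function to be polynomial, and the associated primes of the dual module then bound its degree.
\par
Several ingredients are classical.
Dilated relations appear in \cite{ledrappier} and have been used for rigidity, notably in \cite{ks-rigidity,bh-mixing,silberger}.
Eliminating unknown functions by successive differences is an old device in the theory of functional equations.
It also underlies the generalized von Neumann inequality of Gowers \cite{gowers}, and the functions in Lemma~\ref{l:smoothing} are analogous to the dual functions of that theory.
\par
Section~\ref{s:prelim} contains the algebraic preliminaries.
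In Section~\ref{s:joining} we construct the limit joining of a mixing action.
We use it in Section~\ref{s:continuity} to prove an automatic continuity theorem for measurable solutions of linear equations.
The results stated above are proved in Section~\ref{s:proofs}, and Section~\ref{s:examples} is devoted to examples and remarks.

\section{Preliminaries}
\label{s:prelim}

\subsection{Notation}
We put $\T \coloneqq \R/\Z$, and characters take their values in $\T$.
We write the elements of $R$ as Laurent polynomials $P = \sum_n c_n u^n$, where $u^n = u_1^{n_1}\cdots u_d^{n_d}$.
The ring $R$ is Noetherian.
For an abelian group $E$ and a prime $p$, we set $E[p] \coloneqq \{e \in E : pe = 0\}$.
The symbol $<$ on $\Z^d$ denotes the lexicographic order, and $\Lambda_L \coloneqq \{1,\dots,L\}^d$.
\par
If $\alpha$ is an algebraic $\Z^d$-action on $X$, then $R$ acts on $\T$-valued functions on $X$ by $u^n f \coloneqq f \circ \alpha^n$.
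In particular, the dual $M$ of $X$ is a countable $R$-module.
We use two standard facts (see \cite{schmidt-book}).
The group $X$ is totally disconnected if and only if every element of $M$ has finite order.
The action $\alpha$ is mixing if and only if $u^n - 1$ is injective on $M$ for every $n \neq 0$.

\subsection{The dimension filtration}
Let $E$ be an $R$-module.
The sets $E_j$ are submodules, because $\Ann(e+e') \supset \Ann(e) \cap \Ann(e')$ and $\Ann(Pe) \supset \Ann(e)$.
Every homomorphism $E \to E'$ sends $E_j$ into $E'_j$.
Each $e \in E_j$ is a finite sum of integer multiples of $e$ having prime power order, and these belong to $E_j$.

\begin{lemma}
\label{l:filtration}
The following hold:
\begin{enumerate}[\rm (i)]
\item $(E/E_j)_j = 0$ for every $R$-module $E$ and every $j \geq 0$;
\item if $M$ is the dual of a mixing action, then $M_0 = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
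(i) Suppose that the class of $e \in E$ lies in $(E/E_j)_j$, and let $I$ be the annihilator of this class.
Since $I$ is finitely generated, $Ie$ is a finitely generated submodule of $E_j$.
Hence $Ie$ is killed by an ideal $I'$ which contains a positive integer and satisfies $\dim(R/I') \leq j$.
The ideal $I'I$ kills $e$, contains a positive integer, and satisfies $\dim(R/I'I) \leq j$.
Thus $e \in E_j$.
\par
(ii) If $m \in M_0$, then $R/\Ann(m)$ is a finitely generated ring of dimension at most $0$, and so it is finite.
Therefore $u^n m = m$ for some $n \neq 0$, which implies $m = 0$.
\end{proof}

\subsection{Dilated relations}

\begin{lemma}
\label{l:frobenius}
Let $E$ be an $R$-module and let $e \in E_{d-1}$.
Suppose that $p^a e = 0$, where $p$ is a prime and $a \geq 1$.
Then there exist a finite set $S \subset \{n \in \Z^d : n < 0\}$ and integers $c_n$, $n \in S$, such that
\begin{equation}
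\label{e:frobenius}
e + \sum_{n \in S} c_n u^{p^k n} e = 0 \quad \text{for all } k \geq 0.
\end{equation}
\end{lemma}

\begin{proof}
Let $I \coloneqq \Ann(e)$.
As $R/pR$ has dimension $d$, the ideal $I$ is not contained in $pR$.
Take an element of $I$ which is nonzero modulo $p$, and divide its reduction by its lexicographically leading term.
Lifting the result to $R$, we get a polynomial $P = 1 + \sum_{n<0} b_n u^n \in I + pR$.
\par
Set $P_k \coloneqq 1 + \sum_{n<0} b_n u^{p^k n}$.
Then $P_k \equiv P^{p^k}$ modulo $p$, so that $P_k \in I + pR$.
It follows that $P_k^a \in I + p^aR = I$.
Writing $P^a = 1 + \sum_{n \in S} c_n u^n$, we have $n < 0$ for all $n \in S$ and $P_k^a = 1 + \sum_{n \in S} c_n u^{p^k n}$.
\end{proof}

\begin{lemma}
\label{l:counting}
Let $S \subset \{n \in \Z^d : n < 0\}$ be finite, let $c_n \in \Z$ for $n \in S$, and let $B$ be a finite abelian group.
Then there is a constant $C$ such that, for every $L \geq 1$, the maps $y \colon \Z^d \to B$ satisfying
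\[
y(b) + \sum_{n \in S} c_n\, y(b+n) = 0 \quad \text{for all } b \in \Z^d
\]
have at most $\exp(CL^{d-1})$ distinct restrictions to $\Lambda_L$.
\end{lemma}

\begin{proof}
By induction along the lexicographic order, $y\vert_{\Lambda_L}$ is determined by its values at the points $b \in \Lambda_L$ such that $b + S \not\subset \Lambda_L$.
There are $O(L^{d-1})$ such points.
\end{proof}

\begin{lemma}
\label{l:zero-entropy}
Let $\beta$ be an algebraic $\Z^d$-action on a totally disconnected group $Y$, with dual module $N$.
Then $\beta$ has zero entropy if and only if $N = N_{d-1}$.
\end{lemma}

\begin{proof}
Suppose that $\psi \in N \setminus N_{d-1}$.
Then $\Ann(\psi)$ lies in a prime ideal of dimension $d$ that contains a positive integer, and such an ideal is $pR$ for some prime $p$.
Hence $R\psi$ maps onto $R/pR$.
Dually, a quotient of $Y$ contains the full shift $\F_p^{\Z^d}$, so that the entropy of $\beta$ is at least $\log p$.
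\par
Conversely, suppose that $N = N_{d-1}$.
Every open cover of $Y$ is refined by the partition defined by finitely many characters of prime power order.
This partition has zero entropy by Lemma~\ref{l:frobenius}, with $k = 0$, and Lemma~\ref{l:counting}.
\end{proof}

\subsection{Measurable polynomials}
The next lemma is the usual distance estimate for Reed--Muller codes, in measurable form.

\begin{lemma}
\label{l:measurable-poly}
Let $X$ be a compact metrizable abelian group, let $B$ be a finite abelian group, and let $r \geq 1$.
Let $f \colon X \to B$ be a Borel map such that, for all $h_1,\dots,h_r \in X$, one has $\Delta_{h_1}\cdots\Delta_{h_r}f = 0$ almost everywhere.
Then $f$ coincides almost everywhere with a map which is invariant under an open subgroup of $X$.
\end{lemma}

\begin{proof}
Let $g$ be any map satisfying the hypothesis on $f$, and suppose that $\lambda_X(\{g \neq 0\}) < 2^{-r}$.
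We claim that $g = 0$ almost everywhere.
By Fubini's theorem, for almost every $x$, the identity
\[
\sum_{\omega \in \{0,1\}^r} (-1)^{\omega_1 + \cdots + \omega_r}\, g(x + \omega_1h_1 + \cdots + \omega_rh_r) = 0
\]
holds for almost all $(h_1,\dots,h_r)$.
For fixed $x$ and $\omega \neq 0$, the point $x + \sum_i \omega_i h_i$ has law $\lambda_X$.
So, with positive probability, all the terms with $\omega \neq 0$ vanish.
This gives $g(x) = 0$ and proves the claim.
\par
Translations are continuous in $L^1(\lambda_X)$.
Hence $\lambda_X(\{\Delta_h f \neq 0\}) < 2^{-r}$ for all $h$ near $0$.
Applying the claim to $g = \Delta_h f$, we see that the subgroup $U \coloneqq \{h \in X : \Delta_h f = 0 \text{ a.e.}\}$ is open.
By Fubini's theorem again, $f$ is almost everywhere constant on each coset of $U$.
\end{proof}

\subsection{Tensor products}
If $E^1,\dots,E^k$ are $R$-modules killed by a prime $p$, we let each $u^n$ act diagonally on their tensor product over $\F_p$.

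\begin{proposition}
\label{p:tensor}
Let $E^1,\dots,E^k$ be $R$-modules killed by $p$ and let $1 \leq s \leq d$.
Suppose that every nonzero element of $E^1$ has dimension at least $s$.
Suppose also that $u^n - 1$ is injective on $E^i$ for all $n \neq 0$ and all $2 \leq i \leq k$.
Then every nonzero $\Theta \in E^1 \otimes \cdots \otimes E^k$ satisfies
\[
\dim(\Theta) \geq \min(d, s+k-1).
\]
\end{proposition}

\begin{proof}
We may assume that the $E^i$ are finitely generated.
By primary decomposition (see \cite[Chapter~3]{eisenbud}), $E^i$ embeds in a finite direct sum of modules of finite length over the local rings $R_\pp$, where $\pp \in \Ass(E^i)$.
Intersect $E^i$ with a composition series of this sum.
We get a finite filtration of $E^i$ whose factors are finitely generated submodules of the fraction fields of the rings $R/\pp$.
Each factor therefore embeds in $R/\pp$ for some $\pp \in \Ass(E^i)$.
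\par
It follows that $E^1 \otimes \cdots \otimes E^k$ has a finite filtration, each factor of which embeds in an algebra
\[
D = R/\pp_1 \otimes \cdots \otimes R/\pp_k, \qquad \pp_i \in \Ass(E^i).
\]
Let $I \coloneqq \Ann(\Theta)$.
The leading term of $\Theta$ for this filtration gives a nonzero element $\vartheta$ of one of these algebras $D$, and $I\vartheta = 0$.
\par
Consider the torus $G \coloneqq (\overline{\F}_p^{\,\times})^d$ with its Zariski topology, and let $V_i \subset G$ be the zero set of $\pp_i$.
Since $\F_p$ is perfect, $D$ is reduced.
Hence $\vartheta$ defines a nonzero function on $V_1 \times \cdots \times V_k$.
Choose irreducible components $W_i$ of $V_i$ such that $\vartheta$ does not vanish identically on the irreducible set $W_1 \times \cdots \times W_k$.
For $P \in I$, the equation $P\vartheta = 0$ reads
\[
P(z_1z_2\cdots z_k)\, \vartheta(z_1,\dots,z_k) = 0.
\]
We deduce that $I$ vanishes on the product set $W_1W_2\cdots W_k \subset G$.
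It remains to bound the dimension of the closure of this set.
\par
As $\pp_1$ is the annihilator of a nonzero element of $E^1$, we have $\dim W_1 \geq s$.
Let $i \geq 2$.
We claim that $W_i$ lies in no coset of a proper closed subgroup of $G$.
Otherwise, some monomial $u^n$ with $n \neq 0$ would be constant on $W_i$.
The constant is a root of unity, so that $u^{tn} - 1$ would vanish on $W_i$ for some $t \geq 1$.
The components of $V_i$ are Galois conjugate, and we would get $u^{tn} - 1 \in \pp_i$.
This contradicts the hypothesis on $E^i$.
\par
Let now $W \subsetneq G$ be closed and irreducible.
The closure $W'$ of $WW_i$ is irreducible and contains $Ww$ for every $w \in W_i$.
If $\dim W' = \dim W$, then $Ww = W'$ for all $w \in W_i$.
In that case $W_i$ lies in a coset of the stabilizer of $W$, which is a proper closed subgroup of $G$.
This is impossible, so $\dim W' \geq \dim W + 1$.
By induction, the closure of $W_1W_2\cdots W_k$ has dimension at least $\min(d,s+k-1)$.
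\end{proof}

\section{The limit joining of a mixing action}
\label{s:joining}
Throughout this section, $\alpha$ is a mixing algebraic $\Z^d$-action on $X$.

\subsection{Construction}
Let $\Gamma \coloneqq \bigoplus_p \Z^d$, where $p$ runs over the primes, and let $\iota_p \colon \Z^d \to \Gamma$ be the inclusion of the summand indexed by $p$.
For $k \geq 0$, define a homomorphism $\theta_k \colon \Gamma \to \Z^d$ by
\[
\theta_k(\gamma) \coloneqq \sum_p p^k \gamma_p.
\]
If $\gamma \neq 0$, then $\theta_k(\gamma) \to \infty$ as $k \to \infty$, since the largest prime $p$ with $\gamma_p \neq 0$ gives the dominant term.
\par
Let $\nu_k$ be the image of $\lambda_X$ under the homomorphism
\[
X \to X^\Gamma, \qquad x \mapsto \big(\alpha^{\theta_k(\gamma)}x\big)_{\gamma \in \Gamma}.
\]
The group $X^\Gamma$ is compact and metrizable.
We fix a subsequence along which $\nu_k$ converges weakly to a probability measure $\nu$.
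From now on, all limits in $k$ are taken along this subsequence.

\begin{definition}
We call $\nu$ the \emph{limit joining} of $\alpha$, and we denote its support by $J \subset X^\Gamma$.
\end{definition}

\begin{proposition}
\label{p:joining}
The following hold:
\begin{enumerate}[\rm (i)]
\item $J$ is a closed subgroup, $\nu$ is its Haar measure, and $\nu$ is invariant under the $\Gamma$-shift;
\item for all $\gamma_1,\dots,\gamma_r \in \Gamma$ and all bounded Borel functions $f_1,\dots,f_r$ on $X$, one has
\[
\int_J \prod_{i=1}^r f_i(z_{\gamma_i})\, d\nu(z) = \lim_k \int_X \prod_{i=1}^r f_i\big(\alpha^{\theta_k(\gamma_i)}x\big)\, d\lambda_X(x);
\]
\item if $\gamma \neq \gamma'$, then the map $z \mapsto (z_\gamma,z_{\gamma'})$ sends $J$ onto $X \times X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Each $\nu_k$ is the Haar measure of a closed subgroup.
Its Fourier transform is thus the indicator function of a subgroup of the dual of $X^\Gamma$.
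A pointwise limit of such functions is again the indicator function of a subgroup, so $\nu$ is the Haar measure of a closed subgroup.
Each $\nu_k$ is shift-invariant because $\theta_k$ is a homomorphism, and so is $\nu$.
\par
(ii) For continuous $f_i$, this is the definition of $\nu$.
In general, approximate each $f_i$ in $L^1(\lambda_X)$ by continuous functions with the same uniform bound.
Every coordinate has law $\lambda_X$ under $\nu$ and under each $\nu_k$, so the error is small uniformly in $k$.
\par
(iii) We have $\theta_k(\gamma) - \theta_k(\gamma') \to \infty$.
By (ii) and mixing, the law of $(z_\gamma,z_{\gamma'})$ is $\lambda_X \otimes \lambda_X$.
The image of $J$ is closed and has full measure, so it is $X \times X$.
\end{proof}

Let $f$ be a Borel map from $X$ to a finite set.
Applying (ii) to indicator functions, we see that the joint law of finitely many variables $f(z_\gamma)$ is the limit of the joint laws of the $f(\alpha^{\theta_k(\gamma)}x)$.
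Note also that $\theta_k(\gamma + \iota_p(n)) = \theta_k(\gamma) + p^kn$.
Hence, if $f$ takes its values in a finite subgroup of $\T$ and satisfies \eqref{e:frobenius} almost everywhere for all $k$, then
\begin{equation}
\label{e:limit-relation}
f(z_\gamma) + \sum_{n \in S} c_n f(z_{\gamma + \iota_p(n)}) = 0 \quad \text{for all $\gamma \in \Gamma$ and $\nu$-almost all $z$.}
\end{equation}

\subsection{Conditional expectations}

\begin{lemma}
\label{l:smoothing}
Let $\gamma_1,\dots,\gamma_r \in \Gamma \setminus \{0\}$ and let $f_1,\dots,f_r$ be bounded Borel functions on $X$.
Then there is a continuous function $g$ on $X$ such that:
\begin{enumerate}[\rm (i)]
\item $g(z_0)$ is the conditional expectation of $\prod_i f_i(z_{\gamma_i})$ given $z_0$, with respect to $\nu$;
\item $g$ is the weak limit in $L^2(\lambda_X)$ of the functions $\prod_i f_i \circ \alpha^{\theta_k(\gamma_i)}$.
\end{enumerate}
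\end{lemma}

\begin{proof}
We may assume that $|f_i| \leq 1$.
Let $J_0 \coloneqq \{w \in J : w_0 = 0\}$, and define for $z \in J$
\[
\widetilde{g}(z) \coloneqq \int_{J_0} \prod_{i=1}^r f_i(z_{\gamma_i} + w_{\gamma_i})\, d\lambda_{J_0}(w).
\]
By Proposition~\ref{p:joining}.(iii), the homomorphism $w \mapsto w_{\gamma_i}$ sends $J_0$ onto $X$, and therefore sends $\lambda_{J_0}$ to $\lambda_X$.
It follows that
\[
|\widetilde{g}(z) - \widetilde{g}(z')| \leq \sum_{i=1}^r \big\| f_i(z_{\gamma_i} + \cdot) - f_i(z'_{\gamma_i} + \cdot) \big\|_{L^1(\lambda_X)}.
\]
Thus $\widetilde{g}$ is continuous.
It is $J_0$-invariant, and $z \mapsto z_0$ identifies $J/J_0$ with $X$.
So $\widetilde{g}(z) = g(z_0)$ for a continuous function $g$, which satisfies (i).
\par
The functions in (ii) are uniformly bounded, so it suffices to test them against a bounded Borel function $f_0$.
Assertion (ii) then follows from (i) and Proposition~\ref{p:joining}.(ii), with the additional factor $f_0(z_0)$.
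\end{proof}

\subsection{Determinism}
For a finite Borel partition $\xi$ of $X$, we denote by $\xi(x)$ the atom containing $x$.
The letter $H$ stands for Shannon entropy with respect to $\nu$.

\begin{proposition}
\label{p:determinism}
Suppose that $X$ is totally disconnected and that $\alpha$ has zero entropy.
Let $\xi$ be a finite Borel partition of $X$.
Then $\xi(z_0)$ is, modulo $\nu$, measurable with respect to the family $(\xi(z_\gamma))_{\gamma \neq 0}$.
\end{proposition}

\begin{proof}
Let $\varepsilon > 0$.
The characters of prime power order generate the Borel $\sigma$-algebra of $X$.
So there are finitely many of them, say $m_1,\dots,m_t$, such that the partition $\eta$ defined by their values satisfies $H(\xi(z_0) \mid \eta(z_0)) < \varepsilon$.
Let $\Pi$ be the finite set of primes dividing their orders, and set
\[
F \coloneqq \sum_{p \in \Pi} \iota_p(\Lambda_L) \subset \Gamma.
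\]
Fix $i$, and let $p \in \Pi$ be such that the order of $m_i$ is a power of $p$.
By Lemma~\ref{l:zero-entropy} and Lemma~\ref{l:frobenius}, the character $m_i$ satisfies a relation \eqref{e:limit-relation}.
The set $F$ is a disjoint union of $|F|/L^d$ translates of $\iota_p(\Lambda_L)$.
Applying Lemma~\ref{l:counting} to each translate, we get $H\big((m_i(z_\gamma))_{\gamma \in F}\big) \leq C_i|F|/L$, where $C_i$ does not depend on $L$.
Therefore
\[
H\big((\xi(z_\gamma))_{\gamma \in F}\big) \leq H\big((\eta(z_\gamma))_{\gamma \in F}\big) + \varepsilon|F| \leq \Big(\frac{C_1 + \cdots + C_t}{L} + \varepsilon\Big)|F|.
\]
On the other hand, the chain rule and the shift-invariance of $\nu$ give
\[
H\big((\xi(z_\gamma))_{\gamma \in F}\big) \geq |F| \cdot H\big(\xi(z_0) \mid (\xi(z_\gamma))_{\gamma \neq 0}\big).
\]
Letting $L \to \infty$ and then $\varepsilon \to 0$, we conclude that the last conditional entropy is zero.
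\end{proof}

\section{Automatic continuity for solutions of linear equations}
\label{s:continuity}
Let $\alpha$ be a mixing algebraic $\Z^d$-action on $X$, with dual module $M$.
We denote by $\FF$ the $R$-module of Borel maps $X \to \T$, modulo equality almost everywhere.

\begin{theorem}
\label{t:continuity}
Let $0 \leq j \leq d-1$ and let $f \in \FF_j$.
Then $f$ has a locally constant representative.
This representative satisfies
\[
\Delta_{h_1}\Delta_{h_2}\cdots\Delta_{h_k}f = 0 \quad \text{for all } h_1 \in M_{s-1}^\perp \text{ and } h_2,\dots,h_k \in X,
\]
whenever $1 \leq s \leq d$, $k \geq 1$, and $s + k - 1 > j$.
\end{theorem}

\begin{proof}
We may assume that $f \neq 0$ and that $f$ has order $p^a$ for some prime $p$.
We can then take a representative with values in the finite group $p^{-a}\Z/\Z$.
\par
\medskip
\noindent
{\bf Step 1: continuity.}
By Lemma~\ref{l:frobenius} and \eqref{e:limit-relation}, there are nonzero elements $\gamma_1,\dots,\gamma_r \in \Gamma$ and integers $c_1,\dots,c_r$ such that
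\begin{equation}
\label{e:functional}
f(z_0) + \sum_{i=1}^r c_i f(z_{\gamma_i}) = 0 \quad \text{for $\nu$-almost all } z \in J.
\end{equation}
Here $r \geq 1$, since $f \neq 0$.
Let $h_1,\dots,h_r \in X$.
By Proposition~\ref{p:joining}.(iii), there exist $w^1,\dots,w^r \in J$ such that
\[
w^i_0 = h_i \quad \text{and} \quad w^i_{\gamma_i} = 0 \qquad (1 \leq i \leq r).
\]
Apply the operator $\Delta_{w^1}\cdots\Delta_{w^r}$ to the left-hand side of \eqref{e:functional}, regarded as a function on $J$.
The result vanishes almost everywhere, because $\nu$ is invariant under translation by elements of $J$.
The operators $\Delta_{w^i}$ commute, and $\Delta_{w^i}$ kills the term $c_i f(z_{\gamma_i})$.
What remains is $(\Delta_{h_1}\cdots\Delta_{h_r}f)(z_0)$.
As $z_0$ has law $\lambda_X$, we get $\Delta_{h_1}\cdots\Delta_{h_r}f = 0$ almost everywhere.
\par
By Lemma~\ref{l:measurable-poly}, we may now suppose that $f$ is invariant under an open subgroup $U \subset X$.
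Since $\lambda_X$ has full support, the $r$-fold differences of $f$ vanish everywhere, and $Pf = 0$ everywhere for each $P \in \Ann(f)$.
\par
\medskip
\noindent
{\bf Step 2: the degree.}
Fix $s$ and put $K \coloneqq M_{s-1}^\perp$.
This is a closed $\alpha$-invariant subgroup of $X$.
Consider the integers $k \geq 1$ for which $\Delta_{h_1}\cdots\Delta_{h_k}f \neq 0$ for some $h_1 \in K$ and $h_2,\dots,h_k \in X$.
If there is none, we are done.
Otherwise, Step~1 shows that there is a largest one, which we call $k$.
We must prove that $s + k - 1 \leq j$.
\par
By maximality of $k$, the quantity
\[
\Theta(h_1,\dots,h_k) \coloneqq (\Delta_{h_1}\cdots\Delta_{h_k}f)(x), \qquad (h_1,\dots,h_k) \in K \times X^{k-1},
\]
does not depend on $x$.
Maximality and the identity $\Delta_{h+h'} = \Delta_h + \Delta_{h'} + \Delta_h\Delta_{h'}$ also show that $\Theta$ is additive in each variable.
For $n \in \Z^d$, we have
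\[
\Theta(\alpha^nh_1,\dots,\alpha^nh_k) = (\Delta_{\alpha^nh_1}\cdots\Delta_{\alpha^nh_k}f)(\alpha^nx) = \big(\Delta_{h_1}\cdots\Delta_{h_k}(u^nf)\big)(x).
\]
Hence $\Ann(f)$ kills $\Theta$ for the diagonal action.
After multiplying $\Theta$ by a suitable power of $p$, we may assume that $\Theta \neq 0$ and $p\Theta = 0$.
\par
The map $\Theta$ vanishes as soon as one of its arguments lies in $U$.
So it is a multilinear form on the finite $\F_p$-vector spaces $K/((U \cap K) + pK)$ and $X/(U + pX)$.
Their duals are subspaces of $(M/M_{s-1})[p]$ and $M[p]$, respectively.
Thus $\Theta$ is a nonzero element of
\[
(M/M_{s-1})[p] \otimes M[p]^{\otimes (k-1)},
\]
and $\dim(\Theta) \leq \dim(f) \leq j$.
By Lemma~\ref{l:filtration}.(i), the nonzero elements of the first factor have dimension at least $s$.
Since $\alpha$ is mixing, $u^n - 1$ is injective on $M[p]$ for $n \neq 0$.
Proposition~\ref{p:tensor} gives $\min(d,s+k-1) \leq j$.
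As $j < d$, we conclude that $s + k - 1 \leq j$.
\end{proof}

\section{Proofs}
\label{s:proofs}

\subsection*{Proof of Theorem \ref{t:main}}
By equivariance, the map $\psi \mapsto \psi \circ \varphi$ is a homomorphism of $R$-modules $N \to \FF$.
It therefore sends $N_j$ into $\FF_j$ for each $j$.
We have $N = N_{d-1}$ by Lemma~\ref{l:zero-entropy}.
By Theorem~\ref{t:continuity}, each $\psi \circ \varphi$ has a continuous representative $f_\psi$.
\par
Continuous maps that agree almost everywhere are equal, so $f_{\psi+\psi'} = f_\psi + f_{\psi'}$.
For each $x \in X$, the map $\psi \mapsto f_\psi(x)$ is thus a character of $N$, that is, a point $\varphi'(x) \in Y$.
The map $\varphi' \colon X \to Y$ is continuous.
Since $N$ is countable, $\varphi' = \varphi$ almost everywhere, and hence $\varphi'$ is equivariant everywhere.
\par
By Lemma~\ref{l:filtration}.(ii), we have $M_0^\perp = X$.
Theorem~\ref{t:continuity} with $j = d-1$, $s = 1$, and $k = d$ shows that the $d$-fold differences of every $f_\psi$ vanish.
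Characters separate the points of $Y$, so $\varphi'$ has degree at most $d-1$. \hfill $\Box$

\subsection*{Proof of Corollary \ref{c:ca}}
By Theorem~\ref{t:main}, we may assume that the map $\varphi$ is continuous, with vanishing $d$-fold differences.
By compactness, there is a finite set $\Omega \subset \Z^d$ such that $\varphi(x)(0) = \mu(x\vert_\Omega)$, where $\mu$ is defined on the subspace $\{x\vert_\Omega : x \in \Sigma_1\}$ of $B^\Omega$.
Extend $\mu$ to $B^\Omega$ by composing it with a linear projection onto this subspace.
Its $d$-fold differences still vanish.
\par
In coordinates over $\F_p$, each component of $\mu$ is a polynomial of degree less than $p$ in each variable.
Let $c\,t_1^{a_1}\cdots t_l^{a_l}$ be one of its nonzero terms of maximal total degree.
Taking $a_i$ differences in the $i$-th coordinate direction, for each $i$, gives the nonzero constant $c\,a_1!\cdots a_l!$.
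Hence $a_1 + \cdots + a_l \leq d-1$. \hfill $\Box$

\subsection*{Proof of Theorem \ref{t:triangular}}
Theorem~\ref{t:continuity} with $s = j+1$ and $k = 1$ shows that, for $0 \leq j \leq d-1$,
\begin{equation}
\label{e:invariance}
\psi \circ \varphi \text{ is invariant under translation by } M_j^\perp \text{ whenever } \psi \in N_j.
\end{equation}
Let now $1 \leq j \leq d-1$ and $\psi \in N_j$.
Taking $s = j$ and $k = 2$, we see that $\Delta_h(\psi \circ \varphi)$ is constant for each $h \in M_{j-1}^\perp$.
This constant depends additively and continuously on $h$.
It defines a character of $M_{j-1}^\perp$, that is, an element $L_j\psi \in M/M_{j-1}$, and \eqref{e:triangular} holds.
\par
By \eqref{e:invariance}, this character vanishes on $M_j^\perp$, so that $L_j\psi \in M_j/M_{j-1}$.
By \eqref{e:invariance} for $j-1$, we have $L_j\psi = 0$ if $\psi \in N_{j-1}$.
The map $L_j$ is additive, and it commutes with each $u^n$ because $\varphi$ is equivariant.
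Uniqueness is clear from \eqref{e:triangular}.
\par
Finally, suppose that $M_{j-1} = 0$ and $N = N_j$.
Then \eqref{e:triangular} says that $\varphi(x+h) - \varphi(x)$ is independent of $x$ for every $h \in X$, which means that $\varphi$ is affine. \hfill $\Box$

\subsection*{Proof of Corollary \ref{c:conjugacy}}
Suppose (a) or (b), and apply Theorem~\ref{t:main} to a conjugacy and to its inverse.
We get equivariant polynomial maps $\varphi \colon X \to Y$ and $\varphi' \colon Y \to X$ of degree at most $d-1$.
Their composites are the identity almost everywhere, hence everywhere.
This gives (c).
It is obvious that (c) implies (b).
\par
Suppose (c).
Let $L_j$ and $L'_j$ be the maps associated with $\varphi$ and $\varphi^{-1}$ by Theorem~\ref{t:triangular}.
Let $m \in M_j$, $x \in X$, and $h \in M_{j-1}^\perp$.
By \eqref{e:invariance}, the element $h' \coloneqq \varphi(x+h) - \varphi(x)$ belongs to $N_{j-1}^\perp$.
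Using \eqref{e:triangular} twice, we find
\[
m(h) = m\big(\varphi^{-1}(\varphi(x) + h') - \varphi^{-1}(\varphi(x))\big) = (L'_jm)(h') = (L_jL'_jm)(h).
\]
Thus $L_jL'_j$ is the identity, and so is $L'_jL_j$ by symmetry.
This proves the last assertion of the corollary.
\par
It remains to show that $\varphi_*\lambda_X = \lambda_Y$.
Let $\psi \in N \setminus \{0\}$.
As $N_0 = 0$ and $N = N_{d-1}$, we have $\psi \in N_j \setminus N_{j-1}$ for some $1 \leq j \leq d-1$.
Since $L_j$ is injective, there is $h \in M_{j-1}^\perp$ with $c \coloneqq (L_j\psi)(h) \neq 0$.
By \eqref{e:triangular}, translating by $h$ multiplies the function $\exp(2\pi i\, \psi \circ \varphi)$ by $\exp(2\pi i c) \neq 1$.
Its integral is therefore zero.
So all nontrivial Fourier coefficients of $\varphi_*\lambda_X$ vanish, and (a) follows. \hfill $\Box$

\subsection*{Proof of Theorem \ref{t:factors}}
Let $\mathcal{C}$ be the set of continuous complex functions on $X$ whose classes belong to $L^2(X,\AAA,\lambda_X)$.
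It is a closed, $\alpha$-invariant, unital $*$-subalgebra of $C(X)$.
We claim that it is dense in $L^2(X,\AAA,\lambda_X)$.
\par
Let $V \in \AAA$.
By Proposition~\ref{p:determinism}, applied to the partition $\{V, X \setminus V\}$, the function $z \mapsto 1_V(z_0)$ is a limit in $L^2(\nu)$ of linear combinations of products
\[
\prod_{i=1}^r f_i(z_{\gamma_i}), \qquad \text{where } \gamma_i \neq 0 \text{ and } f_i \in \{1_V, 1_{X \setminus V}\}.
\]
Take conditional expectations given $z_0$.
We find that $1_V$ is a limit in $L^2(\lambda_X)$ of linear combinations of the continuous functions $g$ associated with these products by Lemma~\ref{l:smoothing}.
Each such $g$ is a weak limit of functions $\prod_i f_i \circ \alpha^{\theta_k(\gamma_i)}$, which are $\AAA$-measurable because $\AAA$ is invariant.
The subspace $L^2(X,\AAA,\lambda_X)$ is weakly closed, so $g \in \mathcal{C}$.
This proves the claim.
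\par
Let $Z$ be the Gelfand spectrum of $\mathcal{C}$, and let $\pi \colon X \to Z$ be the map dual to the inclusion $\mathcal{C} \subset C(X)$.
The space $Z$ is compact and metrizable, $\Z^d$ acts on it continuously, and $\pi$ is a continuous equivariant surjection.
The inverse image of the Borel $\sigma$-algebra of $Z$ is generated by $\mathcal{C}$.
By the claim, it equals $\AAA$ modulo null sets. \hfill $\Box$

\subsection*{Proof of Corollary \ref{c:factors}}
(i) Let $\AAA$ be an invariant $\sigma$-algebra on which $\alpha$ is mixing of all orders, and let $\xi$ be a finite $\AAA$-measurable partition.
For distinct $\gamma,\gamma' \in \Gamma$, we have $\theta_k(\gamma) - \theta_k(\gamma') \to \infty$.
By Proposition~\ref{p:joining}.(ii), the variables $\xi(z_\gamma)$, $\gamma \in \Gamma$, are therefore independent.
Proposition~\ref{p:determinism} then shows that $\xi$ is trivial modulo null sets.
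\par
(ii) The action on $Y$ is mixing and has zero entropy, since it is a factor of $\alpha$.
Suppose that some $\psi \in N$ has infinite order.
The module $R\psi$ is Noetherian, so its elements of finite order are all killed by a single integer $t \geq 1$.
Then $tR\psi$ is a nonzero submodule of $N$ which is torsion-free as an abelian group.
Its dual is a nontrivial connected quotient of $Y$, on which the action is mixing.
\par
By a theorem of Schmidt and Ward \cite{sw}, every mixing algebraic $\Z^d$-action on a connected group is mixing of all orders.
This contradicts (i).
Hence $Y$ is totally disconnected, and Theorem~\ref{t:main} applies. \hfill $\Box$

\section{Examples and final remarks}
\label{s:examples}

\subsection{The degree $d-1$ is attained}
\label{s:sharp}
We multiply configurations coordinatewise, as in the examples of \cite{bh-duke,bs}.
Let $d \geq 2$ and $k \coloneqq d-1$.
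Choose distinct monic irreducible polynomials $g_1 = t, g_2,\dots,g_d \in \F_p[t]$.
Let $u_i$ act on the ring
\[
M \coloneqq \F_p[t, g_1^{-1},\dots,g_d^{-1}]
\]
as multiplication by $g_i$.
The $R$-module $M$ is generated by $1$, so its dual is a linear subshift $X \subset \F_p^{\Z^d}$.
This subshift is mixing because the $g_i$ are multiplicatively independent.
It has zero entropy by Lemma~\ref{l:zero-entropy}, because $M = M_1$.
\par
The algebra $M^{\otimes k}$ is a localization of $\F_p[t_1,\dots,t_k]$.
Let $\qq$ be the kernel of the ring homomorphism $R \to M^{\otimes k}$ given by $u_i \mapsto g_i(t_1)\cdots g_i(t_k)$.
Then $R/\qq$ is a domain of dimension at most $k = d-1$.
By unique factorization, $\qq$ contains no $u^n - 1$ with $n \neq 0$.
The dual of $R/\qq$ is therefore a mixing linear subshift $Y \subset \F_p^{\Z^d}$ of zero entropy.
\par
Define $q \colon X^k \to \F_p^{\Z^d}$ by
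\[
q(x_1,\dots,x_k)(n) \coloneqq x_1(n)x_2(n)\cdots x_k(n).
\]
The $n$-th coordinate of $q$ is the multilinear form given by the image of $u^n$ in $M^{\otimes k}$.
Hence $q(X^k) \subset Y$.
Being multilinear and nonzero, $q$ has degree exactly $k$.
It follows that $(x,y) \mapsto (x, y + q(x))$ is a measure-preserving automorphism of degree exactly $d-1$ of the mixing linear subshift $X^k \times Y$, which has zero entropy.

\subsection{The hypotheses}
By the isomorphism theorem for Bernoulli shifts (see \cite{ow}), the full shift $\F_2^{\Z^d}$ is measurably conjugate to an infinite product of nontrivial Bernoulli shifts.
Shifting each factor separately gives uncountably many measurable automorphisms, whereas there are only countably many cellular automata.
So zero entropy cannot be omitted from Theorem~\ref{t:main}.
\par
Mixing cannot be omitted either.
The configurations in $\F_2^{\Z^2}$ that are constant along vertical lines form an ergodic linear subshift of zero entropy.
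Its measurable automorphisms are those of the full shift $\F_2^{\Z}$, and most of them are discontinuous.

\subsection{Groups that are not totally disconnected}
\label{s:connected}
Let $\varphi \colon X \to Y$ be a measurable conjugacy between arbitrary mixing algebraic $\Z^d$-actions of zero entropy.
Denote by $X^\circ$ and $Y^\circ$ the identity components.
By Theorem~\ref{t:main}, the composite $X \to Y \to Y/Y^\circ$ has a polynomial version.
This version is continuous, so it is constant on the cosets of $X^\circ$.
The same holds for $\varphi^{-1}$.
Thus $\varphi$ induces a polynomial conjugacy between $X/X^\circ$ and $Y/Y^\circ$.
\par
Our method says nothing about $\varphi$ along the connected components.
When $X$ is connected, the theorem of Schmidt and Ward gives $J = X^\Gamma$, and the limit joining carries no information.
For such groups we add nothing to the results of \cite{kks,el,bh-tams}.

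\end{document}
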